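# A Tracy–Widom goodness-of-fit test for sparse block models and graphons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spectral goodness-of-fit tests for networks are calibrated by the Tracy–Widom law, which fails for the adjacency matrix when the average degree $d$ is much smaller than $n^{1/3}$. We prove that the law holds for the Bethe Hessian whenever $d\to\infty$, however slowly, and $d\le n^{2/3-\varepsilon}$. This gives a test of the number of communities for ordinary, degree corrected and mixed membership block models, and of the number of detectable components of a graphon. The test estimates no memberships, and its level requires no condition on signal strength. It has full power above the Kesten–Stigum threshold, which is optimal in the minimax sense. The proof rests on a new replacement principle at the spectral edge that needs no local law for sparse matrices.

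## 1. Introduction

The stochastic block model [Holland, Laskey and Leinhardt (1983)] and its degree corrected and mixed membership versions [Karrer and Newman (2011), Airoldi et al. (2008)] explain a network on $n$ nodes by $K$ latent communities. A basic inferential question is whether a proposed number of communities is adequate. Extending work of Bickel and Sarkar (2016), Lei (2016) showed that the extreme eigenvalues of a standardized residual matrix have Tracy–Widom limits, and obtained a calibrated test. That result concerns the ordinary block model. It assumes exact recovery of the memberships and an average degree $d$ of order $n$. Lei asked for tests of degree corrected and graphon models, and suggested that degrees $d\gg n^{2/3}$ might be within reach.

Sparsity has since proved to be a real obstruction. For Erdős–Rényi graphs and balanced block models, the Tracy–Widom law survives, after a shift, when $d\ge n^{1/3+\varepsilon}$ [Lee and Schnelli (2018), Hwang, Lee and Yang (2020)]. For $n^\varepsilon\le d\le n^{1/3-\varepsilon}$ the Erdős–Rényi fluctuations are Gaussian [Huang, Landon and Yau (2020), He and Knowles (2021)]. For $d\ll\log n$ the extreme eigenvalues reflect only the largest degrees [Benaych-Georges, Bordenave and Knowles (2019)], and exact recovery is impossible.

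In this paper we construct a test that remains calibrated in all these regimes. It uses the Bethe Hessian of Saade, Krzakala and Zdeborová (2014). Our main result (Theorem 3.1) is that the first noninformative eigenvalue of this matrix has a Tracy–Widom limit, for a general class of inhomogeneous graphs and with a centering and scaling computed from the data. The degree may diverge arbitrarily slowly, and the number of communities may grow. We also show that the test keeps its level when the communities are too weak to recover (Theorem 3.2), and that it detects an omitted community at the optimal threshold (Theorems 3.3 and 3.5).

The proof exploits an algebraic property of the Bethe Hessian. When an edge is inserted, the higher order terms in the change of the resolvent $G$ involve $G-I$ where one would ordinarily see $G$. At the spectral edge a typical entry of $G-I$ has size $n^{-1/3}$. Replacing all edge variables by dense ones with the same first two moments should then cost only $O(d^{-1/2})$. To make this rigorous, we find a measure of the size of $G-I$ that controls its own increments and build it into the test function. Lindeberg replacement was developed for random matrices by Chatterjee (2006) and Erdős, Yau and Yin (2012), among others. We use the interpolation of Knowles and Yin (2017).

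The closest probabilistic results are those of Huang and Yau (2022), who obtain a Tracy–Widom limit for homogeneous graphs with $d\ge n^\varepsilon$ after a random centering, and Huang, McKenzie and Yau (2024), who treat regular graphs. The closest test is the eigengap ratio test of Wu et al. (2026), who note that its Tracy–Widom calibration may fail in very sparse networks. Tests with other null limits include Hu et al. (2021), Zhang and Amini (2023) and Jin et al. (2025). They rely on accurate estimates of the memberships.

The negative eigenvalues of the Bethe Hessian are known to count communities consistently [Le and Levina (2022), Hwang et al. (2024), Stephan and Zhu (2025), Dong and McKenzie (2026)]. The threshold in our power result is familiar from these papers and from work on the nonbacktracking matrix [Bordenave, Lelarge and Massoulié (2018), Stephan and Massoulié (2022)]. None of them gives a null distribution.

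**Glossary.** For a symmetric matrix $M$, the eigenvalues are $\lambda_1(M)\le\lambda_2(M)\le\cdots$, in *increasing* order, and the singular values are $\sigma_1(M)\ge\sigma_2(M)\ge\cdots$. The operator, Frobenius and nuclear norms are $\|M\|$, $\|M\|_F$ and $\|M\|_*$. For a vector $x$ we write $\langle x\rangle=n^{-1}\sum_ix_i$, and products of vectors are entrywise. Convergence in distribution is denoted by $\rightsquigarrow$.

## 2. Low-rank network models and a goodness-of-fit test

Let $P$ be a symmetric $n\times n$ matrix with entries in $(0,1)$. The adjacency matrix $A$ is symmetric with zero diagonal, and the $A_{ij}$, $i<j$, are independent Bernoulli$(P_{ij})$ variables. All the block models above have the form
$$P_{ij}=\psi_i\psi_j\,\pi_i^TQ\pi_j,$$
where $\psi_i$ is a degree parameter, $\pi_i$ a membership vector and $Q$ a $K\times K$ matrix. We therefore consider
$$H_{0,K_0}:\ \operatorname{rank}(P)\le K_0 .$$

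Let $\rho$ be the largest eigenvalue of $P$, and let $v$ be its positive eigenvector with $\langle v^2\rangle=1$. The scale and center of our limit theorem are
$$\gamma=\frac{\|v\|_1}{\|v\|_3},\qquad \beta=\frac{\sum_iv_i(P^2)_{ii}}{\rho\sum_iv_i}.$$
If all expected degrees are equal, then $\gamma=n^{2/3}$.

With $D$ the diagonal matrix of degrees, the Bethe Hessian is
$$H(r)=(r^2-1)I-rA+D .$$
The test is computed as follows.

1. Let $\hat\rho$ be the largest real $r$ for which $H(r)$ is singular. By the Ihara–Bass formula [Bass (1992)], this is the spectral radius of the nonbacktracking matrix when it exceeds one.
2. Put $\hat v=A^\ell\mathbf 1$ with $\ell=\lceil\log^2\hat\rho\rceil$, and $\hat\gamma=\|\hat v\|_1/\|\hat v\|_3$.
3. If $\hat\rho\le n^{1/4}$, put $\hat\beta=0$. Otherwise let $\hat P$ retain the eigenvalues of $A$ of modulus above $\sqrt{\hat\rho}\log n$, and obtain $\hat\beta$ by substituting $(\hat P,\hat\rho,\hat v)$ in $\beta$.
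4. For each sign and each $j$, put
$$T_j^\pm=\hat\gamma\Big(\hat\beta-\frac{\lambda_j(H(\pm\sqrt{\hat\rho}))}{\hat\rho-1}\Big).$$
Let $T_{n,K_0}$ be the $(K_0+1)$th largest of these $2n$ numbers.

The two signs respond to assortative and disassortative structure. Writing $t(\alpha)$ for the upper $\alpha$ quantile of the Tracy–Widom law $TW_1$, we use the rule
$$\text{reject }H_{0,K_0}\quad\text{if}\quad T_{n,K_0}\ge t(\alpha/2).\tag{1}$$
As in Lei (2016), halving $\alpha$ is a Bonferroni correction, and testing in sequence gives the estimate
$$\hat K=\min\{K_0\ge1:T_{n,K_0}<t(\alpha/2)\}.$$

## 3. Asymptotic null distribution and power

We allow $P$, $d$ and $K_0$ to depend on $n$, and assume the following for some constants $c_0,\tau>0$.

**(A1)** $c_0d/n\le P_{ij}\le d/n$ for all $i,j$, and $d\to\infty$.

**(A2)** $\|P\|_*\le\sqrt d\,n^{1/3-\tau}$.

**Remark.** Under (A1), $\rho\asymp d$, so (A2) implies $d=O(n^{2/3-2\tau})$. A matrix of rank $K$ has $\|P\|_*\le\sqrt K d$, so (A2) holds if $Kd\le n^{2/3-2\tau}$. Finite rank is not required. If $P$ is sampled from a graphon that is bounded above and below and has absolutely summable eigenvalues, then $\|P\|_*=O_P(d)$. The results then apply, conditionally on the latent positions, for all diverging $d\le n^{2/3-\varepsilon}$.

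### 3.1. The asymptotic null distribution

Let $\chi_1>\chi_2>\cdots$ be the Airy$_1$ point process, that is, the joint limit of the largest eigenvalues of the Gaussian orthogonal ensemble under the scaling $n^{2/3}(\lambda-2)$. In particular, $\chi_1\sim TW_1$. Let $K_\pm$ be the number of eigenvalues of $\pm P$ that exceed $\sqrt\rho$.

**Theorem 3.1 (Asymptotic null distribution).** *Assume (A1) and (A2), and that for some $c>0$ no singular value of $P$ lies between $(1-c)\sqrt\rho$ and $(1+c)\sqrt\rho$. Then, for each sign and each fixed $m$,*
$$\big(T^\pm_{K_\pm+1},\dots,T^\pm_{K_\pm+m}\big)\rightsquigarrow(\chi_1,\dots,\chi_m).$$
*In particular, $T^\pm_{K_\pm+1}\rightsquigarrow TW_1$.*

Theorem 3.1 is proved in Section A.5. In the usual asymptotics for block models, the $K$ nonzero eigenvalues of $P$ have order $d$. The gap condition is then automatic and $K_++K_-=K$. If $P$ is also positive semidefinite, rejecting when $T^+_{K+1}\ge t(\alpha)$ has asymptotic size exactly $\alpha$.

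The gap condition is not needed for validity.

**Theorem 3.2 (Type I error control).** *Assume (A1) and (A2). If $H_{0,K_0}$ holds, or more generally if $\sigma_{K_0+1}(P)\le(1-c)\sqrt\rho$ for some $c>0$, then rule (1) rejects with probability at most $\alpha+o(1)$.*

The wider null hypothesis is the relevant one for graphons. It says that at most $K_0$ components rise above the noise.

### 3.2. Asymptotic power and estimation of $K$

**Theorem 3.3 (Asymptotic power).** *Assume (A1) and (A2). If $\sigma_{K_0+1}(P)\ge(1+c)\sqrt\rho$ for some $c>0$, then $T_{n,K_0}\to\infty$ in probability.*

Theorems 3.2 and 3.3 are also proved in Section A.5. Since $T_{n,K_0}$ decreases in $K_0$, they have the following consequence.

**Corollary 3.4.** *Under (A1) and (A2), $\hat K$ is an asymptotic $1-\alpha$ lower confidence bound for $\operatorname{rank}(P)$. Under the assumptions of Theorem 3.1, with $K=K_++K_-$,*
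$$\mathbb P(\hat K<K)\to0,\qquad \mathbb P(\hat K>K)\le\alpha+o(1).$$
*Hence $\hat K$ is consistent if $\alpha\to0$ slowly enough.*

### 3.3. Optimality of the threshold

The results above hold along every sequence of models, and hence uniformly. With $\alpha\to0$ slowly, both error probabilities vanish in the setting of Theorem 3.3. The constant in that theorem cannot be improved.

**Theorem 3.5.** *Fix $K_0\ge1$ and $c,c_0\in(0,1)$, and let $d\to\infty$ with $d=o(n^{2/3-2\tau})$. Among models satisfying (A1) and (A2), no test of $H_{0,K_0}$ against $\sigma_{K_0+1}(P)\ge(1-c)\sqrt\rho$ has both worst-case error probabilities tending to zero.*

The proof, in Section A.6, is a standard second moment calculation in the manner of Mossel, Neeman and Sly (2015).

## 4. Discussion

The failure of the Tracy–Widom law in sparse networks comes from the choice of matrix. Degree fluctuations move the spectral edge of $A$, whereas in $H(\pm\sqrt\rho)$ the diagonal term compensates for them. The edge also depends on $r$ only to second order. This is why an estimate of $\rho$ with relative error $o(n^{-1/3})$ can take the place of a fitted model.

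Several limitations remain. The test concerns rank, so it does not distinguish between block model variants of the same rank. Assumption (A1) allows only bounded degree ratios, and power-law degrees would need new results even for dense matrices. Bounded $d$ is not covered. Finally, our results are asymptotic and we report no simulations. Since the replacement error is of order $d^{-1/2}$, a finite-sample correction may be useful at small degrees.

## Appendix: Proofs

**Additional notation.** Constants $c,C$ may change from line to line. We write $X\prec Y$ or $X=O_\prec(Y)$ if $\mathbb P(|X|>n^\varepsilon Y)\le n^{-C}$ for all $\varepsilon,C>0$ and large $n$. The number of negative eigenvalues of $M$ is $n_-(M)$, and $M>0$ means positive definite. Put
$$z_L=\beta-Ln^{-2/3}.$$

By (A1), the entries of $v$ are of order one, so $\gamma\asymp n^{2/3}$. Also $\beta=O(d/n)=O(n^{-1/3-2\tau})$. The stochastic matrix $P_{ij}v_j/(\rho v_i)$ has entries at least $c/n$, so Doeblin's argument gives
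$$\|(P/\rho)^j-vv^T/n\|_{\infty\to\infty}\le C(1-c)^j.\tag{2}$$

### A.1. Results from random matrix theory

We use the edge local law and edge universality theorem of Alt et al. (2020), specialized to independent entries.

**Lemma A.1.** *Let $M=\operatorname{diag}(a)-W$, where $a$ is bounded and $W$ is real symmetric. Suppose the entries $W_{ij}$, $i\le j$, are independent and centered, with $|W_{ij}|\le Cn^{-1/2}$ and variances $S_{ij}\ge c/n$. For $\operatorname{Im}z>0$ let $m(z)$ be the unique solution with positive imaginary parts of*
$$1/m_i=a_i-z-(Sm)_i.\tag{3}$$
*Let $E_*$ be the left endpoint of the support of the measure with Stieltjes transform $\langle m\rangle$. Suppose that $m$ is uniformly bounded in a fixed neighborhood of $E_*$, and that the density at $E_*+x$ is asymptotic to $\pi^{-1}\gamma_*^{3/2}\sqrt x$ as $x\downarrow0$, with $\gamma_*\asymp1$. Then:*

*(i) $\gamma_*n^{2/3}(E_*-\lambda_j(M))\rightsquigarrow\chi_j$, jointly for finitely many $j$.*

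*(ii) For deterministic unit vectors $x,y$, and $z$ near $E_*$ with $\operatorname{Im}z\ge n^{-1+c}$,*
$$x^T\big((M-z)^{-1}-\operatorname{diag}m\big)y\prec\sqrt{\frac{\operatorname{Im}\langle m\rangle}{n\operatorname{Im}z}}+\frac1{n\operatorname{Im}z}.$$

We also need two elementary facts. Let $G=(M-z)^{-1}$ for a symmetric $M$ and real $z$, and let $B,J$ be symmetric with $J^2=I$. Taking the two Schur complements of $\begin{pmatrix}M-z&B\\B&J\end{pmatrix}$ gives
$$n_-(M-z-BJB)=n_-(M-z)+n_-\big(J-B^2-B(G-I)B\big)-n_-(J),\tag{4}$$
and the two complements have the same nullity.

**Lemma A.2.** *Let $B$ be deterministic. Suppose that for every deterministic $x$ with $\|x\|_2^2\le4\operatorname{tr}B^2$, the event $\{M-z>0,\ |x^T(G-I)x|\le\varepsilon\}$ has probability at least $1-\eta$. Then $\{M-z>0,\ \|B(G-I)B\|_F\le\varepsilon\}$ has probability at least $1-C\eta$.*

*Proof.* Let $\xi,\xi'$ have independent random signs as coordinates in an eigenbasis of $B$, and put $N=B(G-I)B$. Taking $x=B(\xi\pm\xi')$ shows that $M-z>0$ and $|\xi^TN\xi'|\le\varepsilon/2$ with probability at least $1-2\eta$. Given $N$, the Paley–Zygmund inequality gives $|\xi^TN\xi'|\ge\|N\|_F/2$ with probability at least $c$. ∎

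### A.2. A replacement principle

For $i\le j$ and $|h|<1$, define
$$V_{ij}(h)=\frac{h^2(e_ie_i^T+e_je_j^T)-h(e_ie_j^T+e_je_i^T)}{1-h^2}.$$
For a deterministic symmetric $M_0$ and an array $\mathbf h=(h_{ij})$, put
$$M(\mathbf h)=M_0+\sum_{i\le j}V_{ij}(h_{ij}).$$
When $M_0=I$ this is the weighted Bethe Hessian [see Watanabe and Fukumizu (2009)]. In general,
$$M(A/r)=M_0-I+H(r)/(r^2-1).\tag{5}$$

Fix $k\in\{2,3\}$. Let $\mathcal Z$ consist of a fixed number of real points. Let $\mathcal X$ consist of $e_1,\dots,e_n$ and a fixed number of *extra* nonzero deterministic vectors. Both may depend on $n$. If $M-z>0$ for all $z\in\mathcal Z$, set $G=(M-z)^{-1}$ and
$$\Delta_x=x^T(G-I)x,\qquad w_x=|\Delta_x|^k+\frac{\|Gx\|_k^{2k}}n,\qquad F=\sum_{z\in\mathcal Z}\sum_{x\in\mathcal X}w_x.$$
Let $Y$ list, for each $z$, the number $n^{1/k-1}\operatorname{tr}(G-I)$ and the values $\Delta_x$ of the extra vectors. By Hölder's inequality, $\|Y\|_\infty\le F^{1/k}$. If some $M-z$ is not positive definite, set $F=\infty$ and $Y=0$.

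Our test functions are $\Phi(M)=\varphi(F,Y)$, with $\varphi\ge0$ fixed, smooth and compactly supported. We write $\Delta_i$ for $\Delta_{e_i}$.

**Lemma A.3 (Changing one entry).** *Fix $R$ and suppose $F(M)\le R$. There are numbers $\omega_{ij}\ge0$ and $\varphi_{l,ij}$, depending on $M$, with $\sum_{i,j}\omega_{ij}\le Cn$ and $|\varphi_{l,ij}|\le C\omega_{ij}^{l/k}$, such that for $|h|\le c$,*
$$\Big|\Phi(M+V_{ij}(h))-\Phi(M)-\sum_{l=1}^{k-1}\varphi_{l,ij}h^l\Big|\le C\omega_{ij}|h|^k.$$

*Proof.* Fix $z$, and write $g_i=Ge_i$ and $q_i=\|g_i\|_k^k$. The bound $F\le R$ and Cauchy–Schwarz give
$$\sum_i|\Delta_i|^k\le C,\quad \sum_i|\Delta_i|^{k/2}\le C\sqrt n,\quad \sum_i(q_i+q_i^2)\le Cn,\quad\max_iq_i\le C\sqrt n.\tag{6}$$
Since $G>0$ has bounded diagonal, all its entries are bounded. Hence $M+V_{ij}(h)-z>0$ for $|h|\le c$.

The $2\times2$ coefficient matrix of $V_{ij}(h)$ has inverse $-\begin{pmatrix}1&1/h\\1/h&1\end{pmatrix}$. By the Woodbury formula, which also applies when $i=j$, the increment of $G$ is exactly
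$$\theta_1\,(g_ig_j^T+g_jg_i^T)+\theta_2\,(\Delta_jg_ig_i^T+\Delta_ig_jg_j^T),\tag{7}$$
where
$$(\theta_1,\theta_2)=\frac{\big(h(1-hG_{ij}),\ h^2\big)}{(1-hG_{ij})^2-h^2\Delta_i\Delta_j}.$$
Put $\epsilon_0=|G_{ij}|+|\Delta_i|+|\Delta_j|$, which is bounded. Then
$$\theta_1=h+h^2G_{ij}+O(\epsilon_0^2|h|^3),\qquad\theta_2=h^2+O(\epsilon_0|h|^3).\tag{8}$$
For a function of the pair $(i,j)$, write $[f]=n^{-1}\sum_{i,j}f_{ij}$. By (6), $[\epsilon_0^k]\le C$.

Fix $x\in\mathcal X$ and put $y=Gx$. We treat two quantities $U$, each with a scale $s\ge\|U\|_k$ and an exponent $p$:

- (a) the vector $U=Gx$, with $s=\|y\|_k$ and $p=2k$;
- (b) the scalar $U=\Delta_x$, with $s=w_x^{1/k}$ and $p=k$.

By (7), the increment of $U$ has the form $\theta_1U_1+\theta_2U_2$. With $\epsilon_l=\|U_l\|_k/s$, we claim that
$$[\epsilon_1^k]+[\epsilon_1^p]+[\epsilon_2^{k/2}]+[\epsilon_2^p]\le C.\tag{9}$$
In checking this we omit the terms obtained by exchanging $i$ and $j$.

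In case (a), $\|U_1\|_k\le|y_j|q_i^{1/k}$ and $\|U_2\|_k\le|\Delta_jy_i|q_i^{1/k}$. By (6),
$$[|y_j|^kq_i]\le Cs^k,\qquad[|y_j|^{2k}q_i^2]\le Cs^{2k},\qquad[|\Delta_jy_i|^{2k}q_i^2]\le Cs^{2k},$$
and
$$[|\Delta_jy_i|^{k/2}q_i^{1/2}]\le\frac1n\Big(\sum_j|\Delta_j|^{k/2}\Big)s^{k/2}\Big(\sum_iq_i\Big)^{1/2}\le Cs^{k/2}.$$
In case (b), $U_1=y_iy_j$, $U_2=\Delta_jy_i^2$ and $s^k\ge\|y\|_k^{2k}/n$. Here
$$[|U_1|^k]=\frac{\|y\|_k^{2k}}n,\qquad[|U_2|^{k/2}]\le\frac{C\|y\|_k^k}{\sqrt n},\qquad[|U_2|^k]\le\frac{C\|y\|_k^{2k}}n.$$
This proves (9).

Let $\epsilon=\epsilon_0+\epsilon_1+\epsilon_2^{1/2}$ and $\omega^U=\epsilon^k+\epsilon_1^p+\epsilon_2^p$, so that $[\omega^U]\le C$. Say that an increment *has order $\omega$* if it is a polynomial in $h$ of degree less than $k$, with no constant term and with $l$th coefficient $O(\omega^{l/k})$, plus a remainder $O(\omega|h|^k)$.

By (8), the increment of $U/s$ has order $\epsilon^k$. The increment of $\|U/s\|_k^p$ then has order $\omega^U$. When $\epsilon|h|\le1$, this is Taylor's theorem, because the derivatives of $\|\cdot\|_k^p$ up to order $k-1$ are bounded and Lipschitz on bounded subsets of $\ell_k$, uniformly in the dimension. When $\epsilon|h|>1$, the Taylor polynomial is $O(\epsilon^k|h|^k)$, and the function itself is at most $C(1+|h|^p\epsilon_1^p+|h|^p\epsilon_2^p)\le C\omega^U|h|^k$.

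Now $F$ is a weighted sum of the terms $\|U/s\|_k^p$, with total weight at most $2R$. Each coordinate of $Y$ is a weighted sum of terms $U/s$, with total weight at most $R^{1/k}$. Let $\omega$ be the sum of the corresponding $\omega^U$ with all these weights. Then $[\omega]\le C$, and by Hölder's inequality the increment of $(F,Y)$ has order $\omega$. So does that of $\varphi(F,Y)$, by Taylor's theorem when $\omega|h|^k\le1$ and by boundedness otherwise. ∎

**Lemma A.4 (Replacement).** *Let $\mathbf h,\mathbf h'$ be arrays of independent entries, uniformly bounded by $o(n^{-1/k})$ and $o(1)$ respectively, with $\mathbb P(h'_{ij}=0)\ge1/2$. Suppose their first $k-1$ moments agree, except that second moments on the diagonal may differ by $\kappa_n/n$. Put*
$$\mu_n=\kappa_n+n\max_{i\le j}\big(\mathbb E|h_{ij}|^k+\mathbb E|h'_{ij}|^k\big).$$
*Then*
$$\mathbb E\Phi(M(\mathbf h'))\ge\mathbb E\Phi(M(\mathbf h))-C\mu_n\log n-o(1).$$
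*The factor $\log n$ can be omitted if also $\mathbb P(h_{ij}=0)\ge1/2$ for all $i\le j$.*

*Proof.* Choose $R$ such that $\Phi=0$ when $F>R/2$. Suppose $F\le R/2$ and an entry $h=o(n^{-1/k})$ is reset to zero. The entries of $G$ are bounded, so positivity persists, and $G$ changes by a combination of the matrices $g_ag_b^T$, $a,b\in\{i,j\}$, with coefficients $O(|h|)$. By (6), $Gx$ changes by $O(|h|n^{1/(2k)}\|Gx\|_k)$ in $\ell_k$. Also $\Delta_x$ changes by $O(|h|\|Gx\|_k^2)=o(w_x^{1/k})$. Hence $F\le R$ after the reset.

Let $\mathbf h^t$ take each entry independently from $\mathbf h'$ with probability $t$, and from $\mathbf h$ otherwise. Let $M^{ij}$ be $M(\mathbf h^t)$ with entry $ij$ reset to zero. Then
$$\frac{d}{dt}\mathbb E\Phi(M(\mathbf h^t))=\sum_{i\le j}\mathbb E\big[\Phi(M^{ij}+V_{ij}(h'_{ij}))-\Phi(M^{ij}+V_{ij}(h_{ij}))\big].$$
If $F(M^{ij})>R$, the subtracted term vanishes by the first paragraph, so the difference is nonnegative. Otherwise we apply Lemma A.3 and integrate out entry $ij$. Define $\omega_{ij}=0$ when $F>R$. The summand is then at least $-C\mu_nn^{-1}\mathbb E\tilde\omega_{ij}(M^{ij})$, where
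$$\tilde\omega_{ij}=\omega_{ij}+\mathbf 1(i=j)\,\omega_{ii}^{2/3},\qquad\sum_{i\le j}\tilde\omega_{ij}\le Cn.$$

The matrix $M^{ij}$ has the law of $M(\mathbf h^t)$ conditioned on $h^t_{ij}=0$. Therefore
$$\mathbb E\tilde\omega_{ij}(M^{ij})\le\mathbb E\tilde\omega_{ij}(M(\mathbf h^t))/\mathbb P(h^t_{ij}=0).$$
The derivative is thus at least $-C\mu_n/t$, and at least $-C\mu_n$ under the additional condition. Integrate over $[n^{-3},1]$. At $t=n^{-3}$ we have $\mathbf h^t=\mathbf h$ with probability $1-O(1/n)$. ∎

A one-sided inequality is enough. Suppose that $\mathbb E\Phi(M(\mathbf h'))\ge\mathbb E\Phi(M(\mathbf h))-o(1)$ for every $\varphi$, and that $F\le R$ with probability at least $1-\eta$ under $\mathbf h$. For a smooth $f$ with values in $[0,1]$, take $\varphi$ to be a cutoff in $F$ times $1$, $f(Y)$ or $1-f(Y)$. This gives
$$\mathbb P_{\mathbf h'}(F\le R+1)\ge1-\eta-o(1),\qquad|\mathbb E_{\mathbf h'}f(Y)-\mathbb E_{\mathbf h}f(Y)|\le\eta+o(1).\tag{10}$$

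### A.3. A dense reference matrix

Let $r$ be deterministic, of either sign, with $r^2/\rho=1+o(n^{-1/3})$, and put $u=1/r$. For $i<j$, let $h_{ij}$ take the values $\pm u\sqrt{P_{ij}}$ with mean $uP_{ij}$. Its first two moments are those of $uA_{ij}$. Let $h_{ii}=\pm\sqrt{\kappa_n/n}$ with equal probabilities, where $0<\kappa_n\le1$. These diagonal entries serve only to meet the variance condition of Lemma A.1.

Choose $M_0$ so that $\mathbb EM(\mathbf h)=\operatorname{diag}(a)$, with $a=\mathbf 1+u^2P\mathbf 1$. Each $h_{ij}^2$ is constant, so $M(\mathbf h)=\operatorname{diag}(a)-W$, where $W$ has independent entries. Direct calculation gives
$$\|M_0-I-uP\|=O(\sqrt d/n)=o(n^{-2/3}),\tag{11}$$
and $S_{ij}=u^2P_{ij}(1-P_{ij})(1+O(1/n))$ for $i\ne j$. Hence
$$b:=a-\mathbf 1-S\mathbf 1\quad\text{satisfies}\quad b_i=u^2(P^2)_{ii}+O(1/n)=O(d/n).$$

**Lemma A.5.** *Let $k=3$ and let $\kappa_n\to0$ slowly enough.*

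*(i) $\gamma(\beta-\lambda_j(M(\mathbf h)))\rightsquigarrow\chi_j$, jointly for finitely many $j$.*

*(ii) Let $\mathcal Z$ consist of points $z_\zeta$ with fixed $\zeta\ge L$, and let the extra vectors satisfy $\|x\|_2^2\le Cn^{1/3-\tau}$. On the event $\lambda_1(M(\mathbf h))\ge z_{L-1}$, we have $F=O_P(1)$, and $\Delta_x=o_P(1)$ for the extra vectors.*

*Proof. Step 1: the edge.* We have $\|S-u^2P\|_{\infty\to\infty}=O(d/n)$. By (2), $S$ has Perron root $1+\delta$ with $\delta=o(n^{-1/3})$, and Perron vector $\tilde v=v+O(d/n)$ with $\langle\tilde v^2\rangle=1$. Moreover $I-S$ has an inverse on $\tilde v^\perp$ that is bounded in $\ell_\infty$. Put $\delta_*=|\delta|+d/n=o(n^{-1/3})$.

With $m=\mathbf 1+f$, equation (3) reads
$$(I-S)f-\frac{f^2}{1+f}=z\mathbf 1-b.$$
Write $f=\vartheta\tilde v+y$ with $y\perp\tilde v$. The linear map $(y,z)\mapsto(I-S)y-z\mathbf 1$ has a bounded inverse in $\ell_\infty$. By the contraction principle, for complex $|\vartheta|\le c$ there is an analytic solution with $\|y\|_\infty+|z|\le C(|\vartheta|^2+\delta_*)$. Averaging against $\tilde v$ gives
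$$z(\vartheta)=\frac{\langle\tilde vb\rangle}{\langle\tilde v\rangle}-\frac{\langle\tilde v^3\rangle}{\langle\tilde v\rangle}\vartheta^2+O(|\vartheta|^3+\delta_*|\vartheta|+\delta_*^2).$$
By Cauchy's estimates, $z(\vartheta)$ has a nondegenerate real critical point $\vartheta_*=O(\delta_*)$, with critical value $E_*=\beta+o(n^{-2/3})$.

For real $\vartheta$ slightly below $\vartheta_*$, both $z$ and every coordinate of $f$ have positive derivative in $\vartheta$. This branch therefore has $\operatorname{Im}m>0$ just above the real axis, and by uniqueness and analytic continuation it is the solution of (3) near $E_*$. So $m$ is bounded there, and $E_*$ is a square-root edge with
$$\gamma_*=(1+o(1))\langle v\rangle/\langle v^3\rangle^{1/3}=(1+o(1))\gamma n^{-2/3}.$$

To see that $E_*$ is the lowest edge, take a real $z'$ slightly below it, where $m(z')>0$. The iterates of $m\mapsto(a-z-Sm)^{-1}$ started from zero are rational Stieltjes transforms. By monotonicity they lie in $(0,m(z')]$ for real $z\le z'$, so they have no poles there. They converge to $m$ for large $|z|$, so the limiting measure has no mass below $z'$.

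Lemma A.1 now applies for each constant value of $\kappa_n$. By a diagonal argument its conclusions hold if $\kappa_n\to0$ slowly. This proves (i). At $z_*=\beta+\mathrm in^{-2/3}$ it also gives
$$x^T(G(z_*)-I)y\prec n^{-1/3}\|x\|_2\|y\|_2.\tag{12}$$
Because $d$ may diverge slowly, we must remove the factors $n^\varepsilon$ hidden in (12).

*Step 2: the diagonal.* In this step $G=G(z_*)$ and $\Delta_i=G_{ii}-1$. Put
$$X=n^{1/3}\langle\tilde v\Delta\rangle,\qquad \Gamma=n^{-4/3}\|G\|_F^2=n^{1/3}\operatorname{Im}\langle\Delta\rangle\le C|X|.$$
Define $\mathcal D_i=(WG)_{ii}-G_{ii}\sum_jS_{ij}G_{jj}$. The identity $(M-z_*)G=I$ gives
$$\mathcal D=(I-S)\Delta+(b-z_*)(1+\Delta)-\Delta\,(S\Delta).\tag{13}$$

Let $t,t'$ be bounded deterministic real vectors, $\Lambda=\langle t'\Delta\rangle$ and $l\in\{1,2\}$. As in Lee and Schnelli (2018), we apply the cumulant expansion to each $\mathbb E[W_{ij}G_{ij}\bar\Lambda^l]$. For $i\neq j$, the derivatives in $W_{ij}$ are
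$$\partial G_{ij}=G_{ii}G_{jj}+G_{ij}^2,\qquad\partial\Lambda=\frac2n(G\operatorname{diag}(t')G)_{ij}.$$
The terms $G_{ii}G_{jj}$ cancel against the second part of $\mathcal D_i$. By (12), all derivatives of $\Lambda$ are $O_\prec(n^{-2/3})$, and $\partial^2G_{ij}\prec n^{-1/3}$. So the third cumulants contribute $O_\prec(n^{-1/2-(l+1)/3})$. The remainder and the terms $i=j$ contribute $O_\prec(n^{-1-l/3})$; here we use that (12) is stable under changing one entry by $O(n^{-1/2})$. Cauchy–Schwarz and $\|G\|\le n^{2/3}$ now give
$$\big|\mathbb E\langle t\mathcal D\rangle\bar\Lambda^l\big|\le C\,\mathbb E\big[n^{-2/3}\Gamma|\Lambda|^l+n^{-1}\Gamma|\Lambda|^{l-1}\big]+O(n^{-(l+2)/3-c}).\tag{14}$$

First take $l=1$ and $t'=(I-S)t$. By (13), $\langle t\mathcal D\rangle=\Lambda+O_\prec(n^{-1/3-c})$, so $\mathbb E|\Lambda|^2=O(n^{-2/3-c})$. Every bounded deterministic $y$ equals $\langle y\tilde v\rangle\tilde v+(I-S)t$ with $t$ bounded. Hence, uniformly in such $y$,
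$$n^{1/3}\langle y\Delta\rangle=\langle y\tilde v\rangle X+O_{L^2}(n^{-c}).\tag{15}$$
Apply (15) to the rows of $nS$ and to $\tilde v^2$. Then (13) yields
$$n^{2/3}\langle\tilde v\mathcal D\rangle=-(1+\delta)\langle\tilde v^3\rangle X^2+O(1+|X|)+O_{L^2}(n^{-c}).$$
Next take $l=2$ and $t=t'=\tilde v$ in (14). Since $X\prec1$, we obtain $\mathbb E|X|^4\le C(1+\mathbb E|X|^3)$. Thus $X$ and $\Gamma$ are bounded in $L^4$.

Let $G^{(i)}$ be the resolvent with row and column $i$ removed. Schur's formula and (12) give
$$\Delta_i=(S\Delta)_i+\sum_{j\ne j'}W_{ij}G^{(i)}_{jj'}W_{j'i}+O_\prec(n^{-1/3-c}).$$
The first term has $L^3$ norm $O(n^{-1/3})$, by (15) and (12). So does the second, by the moment inequality for quadratic forms and the interlacing bound $\|G^{(i)}\|_F^2\le n^{4/3}(\Gamma+C)$. Hence $\mathbb E\sum_i|\Delta_i|^3\le C$.

*Step 3: real arguments.* Let $z\in\mathcal Z$. On the event in (ii), every eigenvalue $\lambda$ satisfies $|\lambda-z_*|\le C|\lambda-z|$. Therefore $\|G(z)\|_F^2\le Cn^{4/3}\Gamma$, and
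$$|x^T(G(z)-G(z_*))y|^2\le C\,\operatorname{Im}(x^TG(z_*)x)\,\operatorname{Im}(y^TG(z_*)y).$$
So (12) and $\sum_i|\Delta_i|^3=O_P(1)$ hold at $z$ as well. For an extra vector, (12) gives $w_x\prec\|x\|_2^6/n=O(n^{-3\tau})$.

It remains to bound $n^{-1}\sum_i\|Ge_i\|_3^6$, where now $G=G(z)$. Let $\Omega$ be the event that $M-z>0$, $\max_iG_{ii}\le2$ and $\|G\|_F^2\le Rn^{4/3}$. These properties pass to principal submatrices of $M$. For $i\ne j$,
$$G_{ij}=G_{ii}\sum_{j'\neq i}W_{ij'}G^{(i)}_{j'j},\qquad\|G^{(i)}e_j\|_2^2=(G^{(i)}_{jj})^2\big(1+\|G^{(ij)}W_{\cdot j}\|_2^2\big).$$
Apply the Marcinkiewicz–Zygmund inequality first in row $i$ and then in row $j$, each time replacing $\Omega$ by the same event for the submatrix. This gives
$$\mathbb E[\mathbf 1_\Omega G_{ij}^6]\le Cn^{-3}(Rn^{1/3})^3=C_Rn^{-2}.$$
By Minkowski's inequality, $\mathbb E[\mathbf 1_\Omega\|Ge_i\|_3^6]\le C_R$. Since $\Gamma=O_P(1)$, taking $R$ large proves (ii). ∎

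### A.4. The estimated constants

**Lemma A.6.** *Let $\delta_n=n^{-1/3}/\log n$. Then $\mathbb P(|\hat\rho/\rho-1|\le\delta_n)\to1$, $\hat\gamma/\gamma\to1$ in probability, and $\hat\beta-\beta=o_P(n^{-2/3})$.*

*Proof. The estimate $\hat\rho$.* Let $r=\rho(1\pm\delta_n)$, $u=1/r$ and $k=2$. We use three arrays with zero diagonal: the constants $uP_{ij}$; variables equal to $0$ or $2uP_{ij}$ with equal probabilities; and $uA_{ij}$. Choose $M_0$ so that the first array gives $M=I$. Then $\|M_0-I-uP\|\le C_1/n$ for some $C_1$.

Take $z=\pm C_1/n$, with the same sign as in $r$, and an extra vector with $\|x\|_2^2\le\sqrt n$. For the first array, $F=O(1)$ and $\Delta_x=o(1)$. Apply Lemma A.4 twice, with $\mu_n=O(1/n)$ and then $\mu_n=O(1/d)$. By (10), $M(uA)-z>0$ with probability tending to one, and $\Delta_x=o_P(1)$.

Write $uP=BJB$, with $B=|uP|^{1/2}$ and $J$ the sign of $uP$, taken as $+1$ on the kernel. Put $N=B(G-I)B$. Lemma A.2, applied to a multiple of $B$, gives
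$$\|N\|=o_P(n^{-1/2}\operatorname{tr}B^2)=o_P(n^{-1/6-\tau}).$$
Taking $x$ proportional to $v$ gives $v^TNv/n=o_P(n^{-1/2})$. By (2), the eigenvalue $1-u\rho\sim\pm\delta_n$ of $J-B^2$ is at distance at least $c$ from the others. Subtracting $N$ moves it by $O(|v^TNv|/n+\|N\|^2)=o_P(\delta_n)$. By (4) and (5), with probability tending to one, $H(\rho(1+\delta_n))$ is positive definite and $H(\rho(1-\delta_n))$ is not. The latter implies $\hat\rho\ge\rho(1-\delta_n)$.

For the upper bound, we show that $H(r)>0$ and $r>1$ imply $\hat\rho<r$. The off-diagonal entries of $H(r)$ are nonpositive, so $x=(r^2-1)H(r)^{-1}\mathbf 1$ is nonnegative. On directed edges define $y_{i\to j}=(x_i-ux_j)/(1-u^2)$. Then
$$y_{i\to j}=1+u\sum_{l\sim i,\ l\ne j}y_{l\to i}.$$
If some $y_{i\to j}$ is negative, choose one with $x_i$ smallest. Some $y_{l\to i}$ is then negative, so $x_l<ux_i\le x_i$, a contradiction. Hence $y\ge1$, and the display shows that the nonbacktracking matrix has spectral radius below $r$.

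*The estimate $\hat\gamma$.* With probability tending to one, $\ell$ takes one of two deterministic values, so we may treat it as deterministic. Rescale $\hat v$ by $\rho^{-\ell}$. For $m\le4$, expand $\mathbb E(A^\ell\mathbf 1)_i^m$ and $(P^\ell\mathbf 1)_i^m$ over $m$-tuples of walks from $i$. Tuples in which every step reaches a new node contribute equally to both.

If $t\ge1$ steps reach an old node, there are at most $(4\ell)^{2t}$ choices of these steps and of the earlier positions they return to. The other steps form at most $m+t$ runs. Keep only their factors $P_{ab}$, and sum over the runs from last to first using $\|P^j\mathbf 1\|_\infty\le C\rho^j$. The result is at most $C^{m+t}\rho^{m\ell-t}$. Thus the rescaled moments differ by $O(\ell^2/d)$. Together with (2), this gives
$$\mathbb E(\hat v_i-\langle v\rangle v_i)^m=O(\ell^2/d),\qquad m=2,4,\tag{16}$$
and so $\hat\gamma/\gamma\to1$.

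*The estimate $\hat\beta$.* If $\hat\beta$ is set to zero, we may assume $d=O(n^{1/4})$, and then $\beta=O(n^{-3/4})$. Otherwise $d\ge cn^{1/4}$. With probability tending to one, Bernstein's inequality gives $Av\le(1+d^{-1/3})\rho v$ entrywise, so $\|\hat v\|_\infty\le C$. Also $\|A-P\|\le C\sqrt d$ with probability tending to one [Lei and Rinaldo (2015), Theorem 5.2]. Hence $\|\hat P-P\|\le C\sqrt d\log n$, and $\|\hat P\|_*\le2\|P\|_*$ by Weyl's inequality. Therefore
$$\frac1{nd}\Big|\sum_i\hat v_i(\hat P^2-P^2)_{ii}\Big|\le\frac C{nd}\|\hat P-P\|\big(\|\hat P\|_*+\|P\|_*\big)=o(n^{-2/3}).$$
By (16), the substitution of $\hat v$ and $\hat\rho$ adds an error $O_P((d/n)(\ell/\sqrt d+\delta_n))=o_P(n^{-2/3})$. ∎

### A.5. Proof of the null distribution and power

Fix $r_0=\pm\sqrt\rho$ and write $P/r_0=BJB$ as above. By (A2), $\operatorname{tr}B^2=O(n^{1/3-\tau})$. Consider two properties of a random symmetric matrix $M$.

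- **(P1)** $\gamma(\beta-\lambda_j(M))\rightsquigarrow\chi_j$, jointly for finitely many $j$.
- **(P2)** For every $\eta>0$, all sufficiently large fixed $L$, and every $\varepsilon>0$, with probability at least $1-\eta-o(1)$,
$$M-z_L>0\quad\text{and}\quad\big\|B\big((M-z_L)^{-1}-I\big)B\big\|\le\varepsilon.$$

**Lemma A.7.** *With $r$ and $M_0$ as in Section A.3, $M(A/r)$ satisfies (P1) and (P2).*

*Proof.* Let $\mathbf h$ be the reference array. Let $h'_{ij}$ equal zero with probability $1/2$ and $\pm\sqrt2|h_{ij}|$ otherwise, with the same mean as $h_{ij}$. Apply Lemma A.4 with $k=3$, first from $\mathbf h$ to $\mathbf h'$, where $\mu_n=O(n^{-1/2})$. Apply it again from $\mathbf h'$ to $A/r$, where $\mu_n=O(d^{-1/2}+\kappa_n)$ and there is no logarithm. Thus (10) compares $A/r$ with $\mathbf h$. By Lemma A.5, its hypothesis holds for any $\eta$ if $L$ and then $R$ are large. Property (P2) follows from Lemma A.2.

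For (P1), write $\xi_j=n^{2/3}(\lambda_j-\beta)$. The trace coordinate of $Y$ at $z_\zeta$ is
$$s(\zeta)=\sum_j(\xi_j+\zeta)^{-1}-n^{1/3}.$$
When $\xi_1>-L$, put $x_j=(\xi_j+L+1)^{-1}$ and $\nu=\sum_jx_j^2\delta_{x_j}$, a measure on $[0,1]$. Then
$$\frac{s(L+1)-s(L+1+t)}t=\int\frac{\nu(dx)}{1+tx},\qquad0<t\le1.$$
The case $t=1$ bounds the mass of $\nu$ in both models, outside an event of probability $O(\eta)$. The functions $(1+tx)^{-1}$ span a dense subspace of $C[0,1]$, since their closed span contains all monomials.

Hence, for any continuous $f$ whose support is bounded above, $\sum_jf(\xi_j)$ can be approximated arbitrarily well outside that event by a linear combination of finitely many $s(\zeta)$. Apply (10) and let $\eta\to0$. Any finite family of such sums has the same limit law in the two models. Taking $f$ close to indicators of half-lines $(-\infty,x]$ transfers (P1) from Lemma A.5(i), because each $\chi_j$ has a continuous distribution. ∎

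Next we allow $r$ to depend on the data. Let $\hat r=r_0\sqrt{\hat\rho/\rho}$, and let $\mathcal I$ be the interval with endpoints $r_0(1\pm\delta_n)$. By Lemma A.6, $\mathbb P(\hat r\in\mathcal I)\to1$. Let $\mathcal C(r)$ be the first order Taylor polynomial at $r_0$ of
$$\frac{H(r)+(r-1/r)P}{\rho-1}.$$
On $\mathcal I$ the remainder has norm $O(\delta_n^2)=o(n^{-2/3})$.

**Lemma A.8.** *$\mathcal C(\hat r)$ satisfies (P1) and (P2).*

*Proof.* For deterministic $r\in\mathcal I$, (5) and (11) give $\mathcal C(r)=\theta M(A/r)+o(n^{-2/3})$ in norm, with $\theta=1+O(\delta_n)$. Since $\delta_n\beta=o(n^{-2/3})$, property (P1) carries over. Also $\mathcal C(r)-z_L$ lies between the matrices $\theta(M(A/r)-z_{L\pm1})$ in the semidefinite order. Inverting and using $\delta_n\|B\|^2\to0$ gives (P2).

Let $f_j(r)$ be the sum of the $j$ smallest eigenvalues of $\gamma(\mathcal C(r)-\beta)$. It is concave in $r$, because $\mathcal C$ is affine. Let $(Z_-,Z_0,Z_+)$ be a subsequential limit in law of its values at the two endpoints and the midpoint of $\mathcal I$. These variables have the same law, with finite variance, and $Z_0\ge(Z_-+Z_+)/2$. Comparing means gives equality, and comparing variances then gives $Z_-=Z_0=Z_+$. By concavity,
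$$\sup_{r\in\mathcal I}|f_j(r)-f_j(r_0)|=o_P(1).$$
This proves (P1) at $\hat r$.

Suppose the event in (P2) holds at the same three points. Then $\mathcal C(r)-z_L>0$ on $\mathcal I$, and $N(r)=B((\mathcal C(r)-z_L)^{-1}-I)B$ is convex in the semidefinite order. Convexity gives $N(r)\le\varepsilon I$. Writing $r_0$ as a convex combination of $r$ and the opposite endpoint gives $N(r)\ge-3\varepsilon I$. This proves (P2) at $\hat r$. ∎

*Proof of Theorems 3.1–3.3.* Write $\mathcal C=\mathcal C(\hat r)$ and $G(z)=(\mathcal C-z)^{-1}$. Fix $x\in\mathbb R$, and let $z=\beta-x/\gamma+o_P(n^{-2/3})$. By (P1), with probability arbitrarily close to one, $\lambda_1(\mathcal C)>z_L$ and $z$ is at distance at least $cn^{-2/3}$ from the spectrum. Comparing eigenvalues one at a time then gives
$$\pm\big(G(z)-G(z_L)\big)\le C\big(G(z_L)-G(z_{L+1})\big).$$
By (P2) at $L$ and $L+1$, it follows that $\|B(G(z)-I)B\|=o_P(1)$.

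In operator norm,
$$\frac{H(\hat r)}{\rho-1}=\mathcal C-\theta BJB+o_P(n^{-2/3}),\qquad\theta=1+o_P(1).$$
Apply (4) with $\sqrt\theta B$ in place of $B$. An eigenvalue $\mu\ge0$ of $P/r_0$ gives the eigenvalue $1-\theta\mu$ of $J-\theta B^2$, and a negative one gives an eigenvalue below $-1$.

Let $K_\pm(t)$ count the eigenvalues of $\pm P$ above $t\sqrt\rho$. By Weyl's inequality and Lemma A.6, for each fixed $\varepsilon\in(0,1)$, with probability tending to one,
$$K_\pm(1+\varepsilon)\le\#\{j:T_j^\pm\ge x\}-\#\{j:\gamma(\beta-\lambda_j(\mathcal C))\ge x\}\le K_\pm(1-\varepsilon).\tag{17}$$
In each theorem we take $\varepsilon$ smaller than the constant $c$ of its statement.

Under the gap condition, both bounds in (17) equal $K_\pm$. Then (P1) gives Theorem 3.1.

In Theorem 3.2, the two upper bounds sum to at most $K_0$. Rejection therefore requires $\gamma(\beta-\lambda_1(\mathcal C))\ge t(\alpha/2)$ for one of the two signs, which has probability at most $\alpha+o(1)$.

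In Theorem 3.3, the two lower bounds sum to at least $K_0+1$. Hence $\mathbb P(T_{n,K_0}\ge x)\to1$ for every $x$. ∎

### A.6. Proof of the lower bound

*Proof of Theorem 3.5.* Let $p=(1+c_0)d/(2n)$, and take $P=p\mathbf 1\mathbf 1^T$ as the null model. Fix $s\in((1-c)^2,1)$. Let $\Xi$ be an $n\times K_0$ matrix of independent signs, conditioned on the Gram matrix of $(\mathbf 1,\Xi)/\sqrt n$ being within $n^{-1/3}$ of the identity. This event has probability tending to one. The alternative is
$$P=p\big(\mathbf 1\mathbf 1^T+\sqrt{s/(np)}\,\Xi\Xi^T\big).$$
It satisfies (A1) and (A2) for large $n$, and $\sigma_{K_0+1}(P)/\sqrt\rho\to\sqrt s$.

Let $\mathcal L$ be the likelihood ratio of this mixture, let $\Xi'$ be an independent copy of $\Xi$, and put $s'=s/(1-p)$. Under the null,
$$\mathbb E\mathcal L^2=\mathbb E\prod_{i<j}\Big(1+\frac{s'}n(\Xi\Xi^T)_{ij}(\Xi'\Xi'^T)_{ij}\Big)\le\mathbb E\exp\Big(\frac{s'}{2n}\|\Xi^T\Xi'\|_F^2\Big).$$
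Removing the conditioning on $\Xi'$ costs a factor $1+o(1)$. Its columns are then independent and sub-Gaussian, so each contributes at most $\det(I-s'\Xi^T\Xi/n)^{-1/2}$. Thus $\mathbb E\mathcal L^2\le(1-s)^{-K_0^2/2}+o(1)$. By Cauchy–Schwarz, a test whose size tends to zero has average power tending to zero. ∎
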